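\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title[Multilinear Kakeya for convex sets]{The endpoint multilinear Kakeya theorem for arbitrary convex sets via Yau's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to a probability density on $\R^n$ a field of convex bodies which controls its mass on every convex set at once, with a constant $C^n$. This gives an endpoint multilinear Kakeya theorem for convex sets of arbitrary shapes and sizes, together with a converse. It also shows that every $L^p\to L^q(L^r)$ estimate with $r\le q$ for a translation-invariant family of convex averages can be tested on convex bodies. The proof rests on a sharp form of Guth's visibility theorem, obtained from Yau's solution of the Calabi conjecture.
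\end{abstract}

\maketitle

\section{Introduction}

\noindent
The multilinear Kakeya theorem says that the Loomis--Whitney inequality survives when each tube is allowed its own direction. Bennett, Carbery and Tao \cite{BCT} proved it away from the endpoint, and Guth \cite{G} proved the endpoint. The affine-invariant version is due to Bourgain and Guth \cite{BG}, and Carbery and Valdimarsson \cite{CV} derived it from the Borsuk--Ulam theorem. Zhang \cite{Z} and Zorin-Kranich \cite{ZK} extended it to neighbourhoods of subspaces and varieties.

\medskip\noindent
In these theorems all the sets have a common width. A general convex body has $n$ independent length scales, and families of such bodies are central to recent work on the linear Kakeya problem \cite{WZ}. We ask whether the principle behind the theorem holds for them: \emph{does an inequality for translates of fixed convex sets survive when each set is allowed its own shape?} We show that it always does.

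\medskip\noindent
A \emph{shape} is a closed convex set with nonempty interior which is symmetric about the origin, and a \emph{body} is a bounded shape. Let $p_1,\dots,p_m>0$ with $P=\sum_jp_j\ge1$. For shapes $K_j\subseteq\R^n$ put
$$\Lambda(K_1,\dots,K_m)=\sup_{Q}\;|Q|^{1-P}\prod_{j=1}^m|Q\cap K_j|^{p_j}\in(0,\infty],$$
where $Q$ runs over all bodies and $|\cdot|$ is Lebesgue measure.

\medskip\noindent
Curved sets can be treated at no extra cost. A \emph{cell of degree $d\ge1$} is given by a polynomial map $F:\R^n\to\R^k$ of degree at most $d$ and a shape $K\subseteq\R^k$. We write
$$T=\{x:F(x)\in K\},\qquad T_x=\{h:DF(x)h\in K\}$$
for the cell and for its tangent shape at $x$. No bound is placed on $k$. A translate $T=a+K$ of a shape in $\R^n$ is a cell of degree $1$, with $T_x=K$.

\begin{theorem}[Multilinear Kakeya for convex sets]\label{main}
There is an absolute constant $C$ with the following property. Let $\mathcal T_1,\dots,\mathcal T_m$ be finite families of cells of degree $d$ in $\R^n$, and let $a_T\ge0$.

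\smallskip\noindent
{\rm(a)} Suppose that $\Lambda((T_1)_x,\dots,(T_m)_x)\le A$ whenever $T_j\in\mathcal T_j$ and $x\in\bigcap_jT_j$. Then
\begin{equation}\label{MK}
\int_{\R^n}\prod_{j=1}^m\Big(\sum_{T\in\mathcal T_j}a_T\chi_T\Big)^{p_j}\le (Cd)^{nP}A\prod_{j=1}^m\Big(\sum_{T\in\mathcal T_j}a_T\Big)^{p_j}.
\end{equation}

\noindent
{\rm(b)} If $p_1=\dots=p_m=p$ then, with no hypothesis on the families,
$$\int_{\R^n}\Big(\sum_{T_1,\dots,T_m}\frac{\prod_ja_{T_j}\chi_{T_j}(x)}{\Lambda((T_1)_x,\dots,(T_m)_x)^{1/p}}\Big)^{p}dx\le (Cd)^{nP}\prod_{j=1}^m\Big(\sum_{T\in\mathcal T_j}a_T\Big)^{p}.$$
\end{theorem}

\noindent
Conversely, for translates of fixed shapes the constant in \eqref{MK} must be at least $3^{-nP}\Lambda(K_1,\dots,K_m)$; see Proposition \ref{converse}. So mixing shapes costs at most a factor $C^{nP}$. The theorem contains the affine-invariant inequality of \cite{BG,CV} and the endpoint Kakeya--Brascamp--Lieb inequality for subspaces \cite{Z}.

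\medskip\noindent
Theorem \ref{main} follows from a statement about a single density.

\begin{theorem}\label{vis}
Let $\rho$ be a continuous, compactly supported probability density on $\R^n$. There is a Borel family of bodies $Q(x)$, defined where $\rho(x)>0$, such that $|Q(x)|=1/\rho(x)$ and, for every $d$ and every cell $T$ of degree $d$,
\begin{equation}\label{key}
\int_{T\cap\{\rho>0\}}\frac{dx}{|Q(x)\cap T_x|}\le (Cd)^n .
\end{equation}
\end{theorem}

\noindent
For the uniform density on a body $B$, with $Q(x)=B$ and $T=a+K$, inequality \eqref{key} holds with constant $1$. It is then the fact that $|B\cap(a+K)|\le|B\cap K|$, a consequence of the Brunn--Minkowski inequality. Theorem \ref{vis} says that every density behaves in this way if the body may depend on the point. It has a linear consequence as well.

\begin{theorem}\label{linear}
Let $1\le p<\infty$, and let $f\ge0$ be continuous and compactly supported with $\|f\|_p=1$. There is a random body $Q$ such that $f_Q=|Q|^{-1/p}\chi_Q$ satisfies
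\begin{equation}\label{rearr}
\|f*\chi_K\|_r\le C^n\big(\mathbb E\,\|f_Q*\chi_K\|_r^r\big)^{1/r}
\end{equation}
for every body $K$ and every $1\le r<\infty$. Consequently, let $\nu$ be any $\sigma$-finite Borel measure on bodies and let $r\le q<\infty$. If
\begin{equation}\label{mixed}
\Big(\int\|f*\chi_K\|_r^q\,d\nu(K)\Big)^{1/q}\le A\|f\|_p
\end{equation}
holds when $f$ is the characteristic function of a body, then it holds for all $f\in L^p$ with $A$ replaced by $C^nA$.
\end{theorem}

\noindent
Unlike the Riesz rearrangement inequality, \eqref{rearr} changes the function and leaves the kernel alone. Finally, Guth's box estimate for tubes \cite{G} extends to all convex sets.

\begin{corollary}\label{box}
Let $E\subseteq\R^n$ be compact with $|E|>0$. There are bodies $B(x)$, $x\in E$, with $|B(x)|\le C_n|E|$ and the following property. If $K$ is compact and convex and $|K\cap E|\ge\lambda|K|>0$, then $K\subseteq x+\lambda^{-1}B(x)$ for at least half of the points $x\in K\cap E$.

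In particular, suppose that $N$ compact convex sets each have volume $V>0$, and that no convex set $W$ contains more than $A|W|/V$ of them. Then their union has volume at least $c_n(N/A)^{1/2}V$.
\end{corollary}

\noindent
We do not reach the linear Kakeya problem. The Kakeya maximal function corresponds to \eqref{mixed} with $r=\infty$ and $p=q=n$. There the test on bodies is passed uniformly in the width of the tubes, and Besicovitch sets show that the conclusion of Theorem \ref{linear} cannot hold without a loss. Our method gives no bound for that loss.

\medskip\noindent
The closest earlier results are as follows. For tubes, and with an unspecified dimensional constant, Theorem \ref{vis} is in substance Guth's visibility theorem combined with his cylinder estimate. For neighbourhoods of planes and varieties it corresponds to Zhang's B\'ezout estimate \cite{Z}. The constant $\Lambda$ extends the scale-dependent Brascamp--Lieb constants of \cite{Ma,ZK}. Gressman \cite{Gr} used visibility to obtain testing criteria for algebraic Radon-like operators, and Theorem \ref{linear} is in that spirit. What is new here is that the shapes are arbitrary, that nothing depends on their eccentricities, and that the constants have the form $C^n$.

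\medskip\noindent
He and Jian \cite{HJ} and Brazitikos and Carbery \cite{BC} recently proved endpoint inequalities for curved fibres of low regularity by optimal transport. That method uses a fixed Euclidean structure and gives the square of the Brascamp--Lieb constant. To handle arbitrary shapes we need an affine-invariant tool, and we use the \emph{complex} Monge--Amp\`ere equation. This equation was applied to the discrete joints problem by Hu, as reported in \cite{HJ}. Concentrating its right-hand side is an idea of Demailly \cite{D}. For real convex sets, the link between its density and the volume of a body of normal derivatives is found in \cite{BT,BLMR}.

\medskip\noindent
In Section \ref{fields} we define the \emph{degree} of a field $x\mapsto Z(x)$ of convex sets. Such a field takes the place of the directional surface areas of an algebraic hypersurface. Everything rests on the following result, whose two parts have the same constant.

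\begin{theorem}[Sharp visibility]\label{sharp}
{\rm(a)} Every field $Z$ of degree $D$ on an open set $U\subseteq\R^n$ satisfies
$$\int_U|Z(x)|\,dx\le D^n/n!.$$
{\rm(b)} Let $\rho\ge0$ be continuous and compactly supported, and let $D>0$ satisfy $\int\rho<D^n/n!$. Then there is a field $Z$ of degree $D$ on $\R^n$ with $|Z(x)|\ge\rho(x)$ for all $x$.
\end{theorem}

\noindent
{\bf Informal example.} Let $n=2$ and let $\rho$ be roughly uniform on the union of a horizontal and a vertical $1\times\delta$ rectangle. Then $|Q(x)|\sim\delta$. Taking $T$ to be either rectangle forces $Q(x)$ to be comparable to that rectangle at most of its points, so no constant choice of $Q$ will do. If instead $\rho$ is roughly uniform on $\{||x|^2-1|\le\delta\}$, this annulus is a cell of degree $2$, and \eqref{key} forces $Q(x)$ to turn with the tangent to the circle. Theorem \ref{vis} asserts that all requirements of this kind can be met together. \hfill\qedsymbol

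\medskip\noindent
The letters $C$ and $c$ denote positive absolute constants, while $C_n$ and $c_n$ may depend on $n$. We write $B_r$ for the open ball of radius $r$ about $0$ in $\R^n$, $K^\circ$ for the polar of $K$, and $h_K(y)=\sup_{\xi\in K}\xi\cdot y$. Compact convex sets carry the Hausdorff metric. Some elementary facts on convex sets are collected in the Appendix.

\section{A preliminary reduction}

\noindent
We first deduce the other results from Theorem \ref{vis}. The next argument follows the factorisation scheme of \cite[Section 2]{CV}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ be the integrand on the left-hand side, and set $A=1$ in case (b). Take any $\rho$ as in Theorem \ref{vis}. Where $\rho(x)>0$, put
$$S_T(x)=\frac1{|Q(x)\cap T_x|},\qquad G_j(x)=\sum_{T\in\mathcal T_j}a_T\chi_T(x)S_T(x).$$
By \eqref{key}, $\int_{\{\rho>0\}}G_j\le(Cd)^n\sum_{T\in\mathcal T_j}a_T$. Using $Q(x)$ in the definition of $\Lambda$ gives
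\begin{equation}\label{factor}
\rho(x)^{P-1}\le\Lambda((T_1)_x,\dots,(T_m)_x)\prod_jS_{T_j}(x)^{p_j}.
\end{equation}
In case (a), if $G(x)>0$, we apply this to cells $T_j\in\mathcal T_j$ which contain $x$ and have the least value of $S_{T_j}(x)$. In case (b) we take $p$-th roots in \eqref{factor} and sum over the tuples. Either way,
$$\rho^{P-1}G\le A\prod_jG_j^{p_j}\qquad\text{on }\{\rho>0\}.$$
Taking $P$-th roots and applying H\"older's inequality,
$$\int_{\{\rho>0\}}\rho^{1-1/P}G^{1/P}\le(Cd)^nA^{1/P}\prod_j\Big(\sum_{T\in\mathcal T_j}a_T\Big)^{p_j/P}.$$
The supremum of the left-hand side over $\rho$ is $(\int G)^{1/P}$. This follows from $L^P$ duality if $P>1$, and by exhausting $\R^n$ if $P=1$.
\end{proof}

\begin{proposition}\label{converse}
Suppose that \eqref{MK} holds, with a constant $A'$ in place of $(Cd)^{nP}A$, whenever each $\mathcal T_j$ consists of translates of the shape $K_j$. Then $\Lambda(K_1,\dots,K_m)\le3^{nP}A'$.
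\end{proposition}

\begin{proof}
Given a body $Q$, Lemma \ref{convex}(i) covers it by at most $3^n|Q|/|Q\cap K_j|$ translates of $K_j$. Let these form $\mathcal T_j$, with coefficients $1$. The left-hand side of \eqref{MK} is then at least $|Q|$, and the claim follows on rearranging.
\end{proof}

\noindent
For example, let $K_j=L_j^{-1}[-\frac12,\frac12]^{n_j}$ for linear surjections $L_j:\R^n\to\R^{n_j}$. Then $A'$ may be taken to be the Brascamp--Lieb constant of $(L_j,p_j)$, and Theorem \ref{main} gives the endpoint Kakeya--Brascamp--Lieb inequality.

\medskip\noindent
To recover \cite[Theorem 1]{CV}, let $2\le m\le n$ and $p=1/(m-1)$. Let $K_j$ be the $1$-tube about $\R e_j$, where the unit vectors $e_j$ are independent with span $W$. For a body $Q$, let $\ell_j$ be its radius in the direction $e_j$, and let $w$ be the volume of its projection to $W^\perp$, with $w=1$ if $m=n$. Since central chords are the longest, $|Q\cap K_j|\le C_n\ell_j\min(1,w)$. By convexity, $|Q|\ge c_nw|Q\cap W|\ge c_nw\,\ell_1\cdots\ell_m|e_1\wedge\dots\wedge e_m|$. Hence $\Lambda^{-1/p}\ge c_n|e_1\wedge\dots\wedge e_m|$, and Theorem \ref{main}(b) applies.

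\begin{proof}[Proof of Theorem \ref{linear}]
Apply Theorem \ref{vis} to $\rho=f^p$, and let $Q=Q(x)$ with $x$ distributed according to $\rho$. By H\"older's inequality and \eqref{key} for $T=y+K$,
$$(f*\chi_K)(y)^r\le C^{n(r-1)}\int_{y+K}f(x)^r|Q(x)\cap K|^{r-1}dx .$$
Integrating in $y$ gives
$$\|f*\chi_K\|_r^r\le C^{n(r-1)}\int f(x)^r\,|K|\,|Q(x)\cap K|^{r-1}dx.$$
On the other hand, $\chi_Q*\chi_K$ has integral $|Q||K|$ and is supported in $Q+K$. By H\"older's inequality and Lemma \ref{convex}(ii),
$$\|\chi_Q*\chi_K\|_r^r\ge\frac{(|Q||K|)^r}{|Q+K|^{r-1}}\ge4^{-n(r-1)}|Q|\,|K|\,|Q\cap K|^{r-1}.$$
Since $f(x)=|Q(x)|^{-1/p}$ and $\rho(x)=|Q(x)|^{-1}$, these two bounds give \eqref{rearr}.

For $q\ge r$, Jensen's inequality lets us replace the $r$-th moment in \eqref{rearr} by the $q$-th. Integrating against $\nu$ and using $\|f_Q\|_p=1$ proves the second assertion for our $f$. It extends to $L^p$ by approximating $|f|$ and using Fatou's lemma.
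\end{proof}

\begin{proof}[Proof of Corollary \ref{box}]
Choose $\rho$ with $\rho\ge1/(2|E|)$ on $E$, so that $|Q(x)|\le2|E|$ there. Let $K'=K-K$. Then $K$ lies in a translate of $K'$, and $|K'|\le4^n|K|$ by the Rogers--Shephard inequality \cite{RS}. By \eqref{key} and Chebyshev's inequality, at least half of the points $x\in K\cap E$ satisfy
$$|Q(x)\cap K'|\ge c_n|K\cap E|\ge c_n\lambda|K'|.$$
For these points Lemma \ref{convex}(iii) gives $K-x\subseteq K'\subseteq C_n\lambda^{-1}Q(x)$. We take $B(x)=C_nQ(x)$.

For the last assertion let $E$ be the union and $\lambda=1$. Each $x+B(x)$ contains at most $C_nA|E|/V$ of the sets. Integrating over $x\in E$ gives $NV/2\le C_nA|E|^2/V$.
\end{proof}

\section{Fields of convex sets and their degree}\label{fields}

\noindent
A continuous plurisubharmonic function $u:\C^n\to\R$ has \emph{growth $D$} if $u(z)\le D\log^+|z|+O(1)$. Let $U\subseteq\R^n$ be open, and let $x\mapsto Z(x)$, $x\in U$, be a Borel family of nonempty compact convex subsets of $\R^n$, symmetric about the origin. We call $Z$ a {\bf field of degree $D$ on $U$} if there is a $u$ of growth $D$ which is Lipschitz in a complex neighbourhood of each point of $U$, and which satisfies
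\begin{equation}\label{def}
\liminf_{s\downarrow0}\frac{u(x+isy)-u(x)}{s}\ge2\pi\,h_{Z(x)}(y)\qquad(x\in U,\ y\in\R^n).
\end{equation}
We call $u$ a \emph{potential} for $Z$. A field of degree $D$ also has any larger degree.

\medskip\noindent
As a warm-up, let $n=1$ and let $\rho\ge0$ be smooth with compact support. Then $u(z)=\int\log|z-t|\,\rho(t)\,dt$ has growth $\int\rho$, and its derivative at $x\in\R$ in either normal direction is $\pi\rho(x)$. So $[-\rho(x)/2,\rho(x)/2]$ is a field of degree $\int\rho$, in agreement with Theorem \ref{sharp}.

\begin{lemma}\label{rules}
{\rm(i)} If $Z_1,Z_2$ are fields of degrees $D_1,D_2$ on $U$ and $t_1,t_2\ge0$, then $t_1Z_1+t_2Z_2$ is a field of degree $t_1D_1+t_2D_2$ on $U$.

\noindent
{\rm(ii)} Let $Z$ be a field of degree $D$ on $U\subseteq\R^k$, and let $F:\R^n\to\R^k$ be polynomial of degree at most $d$. Then $DF(x)^tZ(F(x))$ is a field of degree $dD$ on $F^{-1}(U)$.
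\end{lemma}

\begin{proof}
For (i) use $t_1u_1+t_2u_2$. For (ii) use $u\circ F$, which has growth $dD$. Since $F$ is real, $F(x+isy)=F(x)+isDF(x)y+O(s^2)$. The error does not affect \eqref{def}, because $u$ is Lipschitz near $F(x)$.
\end{proof}

\noindent
Applying (ii) and Theorem \ref{sharp}(a) to a line gives $\int2h_{Z(a+te)}(e)\,dt\le D$. This is the analogue of Guth's cylinder estimate. The next lemma allows an arbitrary cell to replace the line. Its potential is Lundin's extremal function \cite{L}.

\begin{lemma}\label{cell}
If $T$ is a cell of degree $d$, then $x\mapsto T_x^\circ$ is a field of degree $4\pi d$ on an open set containing $T$.
\end{lemma}

\begin{proof}
Let $T=F^{-1}(K)$. The set $K^\circ$ is compact. Let $\gamma(\zeta)=\log|\zeta+\sqrt{\zeta^2-1}|\ge0$ be the Green function of $[-1,1]$. It is continuous and subharmonic on $\C$, has growth $1$, vanishes on $[-1,1]$ and is locally Lipschitz away from $\pm1$. Its level curves are ellipses with semi-minor axis $\sinh\gamma$, so $\sinh\gamma(\zeta)\ge|\operatorname{Im}\zeta|$. Put
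$$u(w)=\max_{\xi\in K^\circ}\gamma(\xi\cdot w/2),\qquad w\in\C^k.$$
This function is continuous and plurisubharmonic, with growth $1$. If $w$ is real and in the interior of $2K$, then $\max_\xi|\xi\cdot w/2|<1$. Hence $u$ is Lipschitz near $w$, $u(w)=0$, and $\sinh u(w+isy)\ge s\,h_{K^\circ}(y)/2$. So the constant field $K^\circ/4\pi$ has degree $1$ on the interior of $2K$. Since $T_x^\circ=DF(x)^tK^\circ$, Lemma \ref{rules} completes the proof.
\end{proof}

\section{Application of the main result to convex sets}

\noindent
We use the inequalities of Bourgain--Milman and Santal\'o (see \cite{BM}): there are absolute constants $c_0>0$ and $C_0\ge1$ such that every body $L\subseteq\R^n$ satisfies
\begin{equation}\label{mahler}
(c_0/n)^n\le|L|\,|L^\circ|\le(C_0/n)^n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{vis}, given Theorem \ref{sharp}]
By Theorem \ref{sharp}(b) there is a field $Z$ of degree $2n$ with $|Z(x)|\ge\rho(x)$. Where $\rho(x)>0$, put $Q_0(x)=nZ(x)^\circ$, and let $Q(x)$ be the dilate of $Q_0(x)$ of volume $1/\rho(x)$. By \eqref{mahler}, $|Q_0(x)|\le C_0^n/\rho(x)$, so $Q(x)\supseteq C_0^{-1}Q_0(x)$.

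Now let $T$ be any cell of degree $d$. The polar of $Q_0(x)\cap T_x$ is the convex hull of $n^{-1}Z(x)\cup T_x^\circ$, which is contained in $n^{-1}(Z(x)+nT_x^\circ)$. Using \eqref{mahler} again,
$$\frac1{|Q(x)\cap T_x|}\le\frac{C_0^n}{|Q_0(x)\cap T_x|}\le(C_0/c_0)^n\,|Z(x)+nT_x^\circ|.$$
By Lemmas \ref{rules} and \ref{cell}, $Z(x)+nT_x^\circ$ is a field of degree $2n+4\pi nd\le15nd$ on an open set containing $T$. Theorem \ref{sharp}(a) gives
$$\int_T|Z(x)+nT_x^\circ|\,dx\le\frac{(15nd)^n}{n!}\le(15ed)^n,$$
and \eqref{key} follows.
\end{proof}

\noindent
It remains to prove Theorem \ref{sharp}.

\section{Yau's theorem and a volume bound}

\noindent
Write $z=x+iy$. For a smooth real function $u$ on $\C^n$, let $Hu$ be the Hermitian matrix
$$(Hu)_{jk}=4\frac{\partial^2u}{\partial z_j\partial\bar z_k}=u_{x_jx_k}+u_{y_jy_k}+i(u_{x_jy_k}-u_{y_jx_k}).$$
Then $u$ is plurisubharmonic exactly when $Hu\ge0$. For $\psi=\frac12\log(1+|z|^2)$ we have $\det H\psi=2^n(1+|z|^2)^{-n-1}$, whose integral over $\C^n$ is $(2\pi)^n/n!$. We need Yau's theorem \cite{Y} only on projective space, where it reads as follows.

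\begin{theorem}[Yau]
Let $\Phi$ be a smooth positive function on $\C\mathbb P^n$ with $\int_{\C^n}\Phi\det H\psi=\int_{\C^n}\det H\psi$. Then there is a smooth real function $\theta$ on $\C\mathbb P^n$ such that, on $\C^n$, $H(\psi+\theta)>0$ and $\det H(\psi+\theta)=\Phi\det H\psi$.
\end{theorem}

\begin{lemma}\label{MA}
{\rm(i)} If $u$ is smooth and has growth $D$, then $\int_{\C^n}\det Hu\le(2\pi D)^n/n!$.

\noindent
{\rm(ii)} Let $g\ge0$ be smooth and compactly supported on $\C^n$, with $\int g<(2\pi D)^n/n!$. Then there is a smooth plurisubharmonic $u$ such that $u-D\psi$ is bounded and $\det Hu\ge g$.
\end{lemma}

\begin{proof}
Part (i) is standard. Fix $D'>D$ and $R>0$, and let $w$ be a regularised maximum of $u$ and $D'\psi-A$. It is smooth and plurisubharmonic. For large $A$ it equals $u$ on $\{|z|\le R\}$, and it equals $D'\psi-A$ outside a compact set. Since $\det Hw$ is a constant multiple of the density of $(i\partial\bar\partial w)^n$, Stokes' theorem gives $\int\det Hw=(2\pi D')^n/n!$. Now let $R\to\infty$ and $D'\to D$.

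For (ii), apply Yau's theorem to $\Phi=\kappa+g/(D^n\det H\psi)$, where the constant $\kappa>0$ is chosen to give the correct integral. Take $u=D(\psi+\theta)$.
\end{proof}

\section{Outline of the proof of Theorem \ref{sharp}}

\noindent
A potential has a corner along $\R^n$. Near the corner $Hu$ is dominated by the real Hessian $u_{yy}$. The integral of $\det u_{yy}$ over a slice $x=\text{const}$ is the volume of a set of gradients. So the mass which $\det Hu$ places above $x$ should be $(2\pi)^n|Z(x)|$, where $Z$ is the largest field with potential $u$. The two parts of Theorem \ref{sharp} then correspond to the two parts of Lemma \ref{MA}.

\medskip\noindent
To justify this we average over \emph{real} translations. Such averaging controls the remaining entries of $Hu$ without rounding the corner. It also preserves lower bounds for $\det Hu$. In both of the following sections, $\varphi_\eta$ is a standard mollifier on $\R^n$, supported in $B_\eta$.

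\section{Slices}

\noindent
In this section we prove Theorem \ref{sharp}(a).

\begin{lemma}\label{slice}
Let $v$ be smooth and plurisubharmonic, let $x\in\R^n$ and let $0<r\le1$. Suppose that $|\nabla_yv|\le M$ and $\|Hv-v_{yy}\|\le M$ on $x+iB_r$, where $M>0$. Then $g(y)=v(x+iy)+M|y|^2/2$ is convex on $B_r$, and
$$|\nabla g(B_r)|\le\int_{B_r}\det Hv(x+iy)\,dy+r|B_{4M}|.$$
\end{lemma}

\begin{proof}
The Hessian $G=v_{yy}+MI$ of $g$ satisfies $0\le Hv\le G\le Hv+2MI$. Let $\mu_j\ge0$ be the eigenvalues of $Hv$. Since $r\le1$,
$$\det G-\det Hv\le\prod_j(\mu_j+2M)-\prod_j\mu_j\le r\prod_j\Big(\mu_j+\frac{2M}r\Big)\le r\det\Big(G+\frac{2M}rI\Big).$$
The last determinant is the Jacobian of $y\mapsto\nabla g(y)+2My/r$. This map is injective and sends $B_r$ into $B_{4M}$, so its Jacobian has integral at most $|B_{4M}|$. Finally, $|\nabla g(B_r)|\le\int_{B_r}\det G$.
\end{proof}

\noindent
Let $u$ be a potential for $Z$, and let $X\subseteq U$ be compact. Choose $\delta\in(0,1)$ so that $X+B_{2\delta}\subseteq U$ and $u$ is Lipschitz on $X+B_{2\delta}+iB_{2\delta}$. By \eqref{def}, $Z$ is bounded on $X+B_{2\delta}$. For $\eta,\sigma\in(0,\delta)$ put
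$$u_\eta(z)=\int u(z-a)\varphi_\eta(a)\,da,\qquad v_\sigma(z)=\int u_\eta(z-ib)\varphi_\sigma(b)\,db.$$
For $x\in X$, let $Z_\eta(x)$ be the convex set with support function $\int h_{Z(x-a)}\varphi_\eta(a)\,da$. The difference quotients in \eqref{def} are bounded, so Fatou's lemma shows that \eqref{def} holds for $u_\eta$ and $Z_\eta$ on $X$.

\medskip\noindent
Fix $\eta$ and $r\in(0,\delta)$. Each $v_\sigma$ is smooth and has growth $D$. Every entry of $Hv_\sigma-(v_\sigma)_{yy}$ involves a derivative in $x$, which can be placed on $\varphi_\eta$, and one further derivative, which can be placed on $u$. Thus Lemma \ref{slice} applies to $v_\sigma$ at every $x\in X$, with an $M$ independent of $\sigma$, $r$ and $x$.

\medskip\noindent
As $\sigma\to0$, the convex functions $g_\sigma(y)=v_\sigma(x+iy)+M|y|^2/2$ converge uniformly on $B_r$ to $g(y)=u_\eta(x+iy)+M|y|^2/2$. So $g$ is convex, and \eqref{def} gives
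$$g(y)\ge g(0)+2\pi h_{Z_\eta(x)}(y)\qquad(y\in B_r).$$
If $\xi$ is an interior point of $2\pi Z_\eta(x)$, then $g(y)-\xi\cdot y$ has a strict minimum at $0$. For all small $\sigma$, the function $g_\sigma(y)-\xi\cdot y$ therefore has a local minimum in $B_r$, and so $\xi\in\nabla g_\sigma(B_r)$. It follows that
$$\liminf_{\sigma\to0}|\nabla g_\sigma(B_r)|\ge(2\pi)^n|Z_\eta(x)|.$$
We integrate over $X$ and use Lemma \ref{slice}, Fatou's lemma and Lemma \ref{MA}(i). This gives
$$(2\pi)^n\int_X|Z_\eta(x)|\,dx\le\frac{(2\pi D)^n}{n!}+r|B_{4M}|\,|X|.$$
Letting $r\to0$, we obtain $\int_X|Z_\eta|\le D^n/n!$.

\medskip\noindent
Apply the Lebesgue differentiation theorem to $h_{Z(\cdot)}(y)$ for a countable dense set of $y$. It shows that $Z_\eta(x)\to Z(x)$ for almost every $x\in X$ as $\eta\to0$. By Fatou's lemma, $\int_X|Z|\le D^n/n!$. Since $X$ was arbitrary, Theorem \ref{sharp}(a) is proved.

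\section{Concentration}

\noindent
In this section we prove Theorem \ref{sharp}(b). We first need a bound which is uniform as the mass of $\det Hu$ concentrates on $\R^n$.

\begin{lemma}\label{L1}
Let $u$ be continuous and plurisubharmonic, with $u-D\psi$ bounded and $\max_{|z|\le1}u=0$. Then $u(z)\le D\log^+|z|$. Moreover, for every $R\ge1$ and $|y|\le R$,
$$\int_{B_R}|u(x+iy)|\,dx\le C(n,D,R).$$
\end{lemma}

\begin{proof}
The maximum principle, applied outside the unit disc of each complex line through $a$, gives
$$u(z)\le\max_{|w-a|\le1}u(w)+D\log^+|z-a|.$$
With $a=0$ this is the first assertion. With $a=i(R+2)(1,\dots,1)$ it provides a point $w$ such that $|w-a|\le1$ and $u(w)\ge-D\log(1+|a|)$.

For $|y|\le R$ we have $1\le\operatorname{Im}w_j-y_j\le2R+3$ and $|\operatorname{Re}w_j|\le1$. A subharmonic function of logarithmic size on a half-plane is dominated by the Poisson integral of its boundary values. Using this in each variable in turn,
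$$u(w)\le\int_{\R^n}u(x+iy)\prod_jP_j(x_j)\,dx,$$
where the Poisson kernels $P_j(t)$ are comparable to $(1+t^2)^{-1}$, with constants depending only on $R$. The first assertion bounds the contribution of the positive part of $u$. Hence the contribution of the negative part is bounded too.
\end{proof}

\noindent
Let $\rho$ and $D$ be as in Theorem \ref{sharp}(b). By uniform continuity we can choose $\eta\in(0,1)$ and a smooth, compactly supported $f\ge0$ such that $\int f<D^n/n!$ and $f(x-a)\ge\rho(x)$ for all $x$ and all $|a|\le\eta$. For $0<\sigma<1$, Lemma \ref{MA}(ii) provides $u_\sigma$ with
$$\det Hu_\sigma(x+iy)\ge(2\pi)^nf(x)\varphi_\sigma(y).$$
We add a constant so that $\max_{|z|\le1}u_\sigma=0$, and put $v_\sigma(z)=\int u_\sigma(z-a)\varphi_\eta(a)\,da$. The real part of $Hv_\sigma$ is the average of $Hv_\sigma$ and its complex conjugate, and $\det^{1/n}$ is concave on positive semidefinite Hermitian matrices. Using this concavity twice,
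\begin{equation}\label{lower}
\det\big((v_\sigma)_{xx}+(v_\sigma)_{yy}\big)\ge\det Hv_\sigma\ge(2\pi)^n\rho(x)\varphi_\sigma(y).
\end{equation}

\medskip\noindent
Fix $R\ge2$. By Lemma \ref{L1}, $v_\sigma$ and its $x$-derivatives of order at most $2$ are bounded on $B_R+iB_R$, uniformly in $\sigma$. Choose $M=M_R$ with $(v_\sigma)_{xx}<MI$ there. For $x\in B_R$, the function
$$g_\sigma(y)=v_\sigma(x+iy)+M|y|^2/2$$
has Hessian greater than $(v_\sigma)_{xx}+(v_\sigma)_{yy}\ge0$. It is thus strictly convex and uniformly bounded on $B_R$, and hence uniformly Lipschitz on $B_{R/2}$. Consequently the $v_\sigma$ are uniformly Lipschitz on each compact subset of $\C^n$. Along a sequence $\sigma\to0$ they converge locally uniformly to a locally Lipschitz plurisubharmonic function $v$. It has growth $D$, since $v_\sigma(z)\le D\log(1+|z|)$.

\medskip\noindent
Fix $x\in B_R$. Let $W(x)$ be the subdifferential at $0$ of the convex function $g=\lim g_\sigma$. It is a nonempty compact convex set, and
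\begin{equation}\label{support}
h_{W(x)}(y)=\lim_{s\downarrow0}\frac{v(x+isy)-v(x)}s.
\end{equation}
In particular $W(x)$ does not depend on $R$ and is Borel in $x$. As $\nabla g_\sigma$ is injective, \eqref{lower} gives
$$|\nabla g_\sigma(B_\sigma)|=\int_{B_\sigma}\det D^2g_\sigma\ge(2\pi)^n\rho(x).$$
Suppose that $\xi_\sigma=\nabla g_\sigma(y_\sigma)$ with $y_\sigma\in B_\sigma$. The $\xi_\sigma$ are bounded, and $g_\sigma(y)\ge g_\sigma(y_\sigma)+\xi_\sigma\cdot(y-y_\sigma)$. So every limit point of $\xi_\sigma$ belongs to $W(x)$. Thus $\nabla g_\sigma(B_\sigma)$ eventually lies in any given neighbourhood of $W(x)$, and therefore
$$|W(x)|\ge(2\pi)^n\rho(x).$$

\medskip\noindent
Finally we symmetrise. Put
$$u(z)=\tfrac12\big(v(z)+v(\bar z)\big),\qquad Z(x)=\frac1{4\pi}\big(W(x)-W(x)\big).$$
Then $u$ is locally Lipschitz and has growth $D$, and \eqref{support} gives \eqref{def} with equality. By the Brunn--Minkowski inequality, $|Z(x)|\ge(2\pi)^{-n}|W(x)|\ge\rho(x)$. This completes the proof of Theorem \ref{sharp}.

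\section{Appendix -- Three facts about convex sets}

\begin{lemma}\label{convex}
Let $Q$ be a body and $K$ a shape in $\R^n$.

\noindent
{\rm(i)} $Q$ can be covered by at most $3^n|Q|/|Q\cap K|$ translates of $K$.

\noindent
{\rm(ii)} If $K$ is a body, then $|Q+K|\,|Q\cap K|\le4^n|Q|\,|K|$.

\noindent
{\rm(iii)} If $K$ is a body and $|Q\cap K|\ge\tau|K|$ with $\tau>0$, then $K\subseteq(n/\tau)Q$.
\end{lemma}

\begin{proof}
Write $L=Q\cap K$.

(i) Take a maximal set of points $x_i\in Q$ with $x_i-x_j\notin L$ for $i\ne j$. The sets $x_i+L$ cover $Q$, while the sets $x_i+L/2$ are disjoint and lie in $\frac32Q$.

(ii) Let $y=(a+b)/2$ with $a\in Q$ and $b\in K$. Then $Q\cap(y-K)$ contains $(a+L)/2$. So $\chi_Q*\chi_K\ge2^{-n}|L|$ on $(Q+K)/2$, and we integrate.

(iii) Let $\xi$ be a unit vector and let $s$ be the $(n-1)$-dimensional volume of $K\cap\xi^\perp$. By Brunn's theorem no parallel section is larger, so $|L|\le2s\,h_Q(\xi)$. Since $K$ contains a double cone over this section, $|K|\ge2s\,h_K(\xi)/n$. Hence $h_K(\xi)\le(n/\tau)h_Q(\xi)$ for every $\xi$.
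\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} E.~Bedford and B.~A.~Taylor, The complex equilibrium measure of a symmetric convex set in $\R^n$, Trans. Amer. Math. Soc. 294 (1986), 705--717.

\bibitem{BCT} J.~Bennett, A.~Carbery and T.~Tao, On the multilinear restriction and Kakeya conjectures, Acta Math. 196 (2006), 261--302.

\bibitem{BG} J.~Bourgain and L.~Guth, Bounds on oscillatory integral operators based on multilinear estimates, Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem{BM} J.~Bourgain and V.~D.~Milman, New volume ratio properties for convex symmetric bodies in $\R^n$, Invent. Math. 88 (1987), 319--340.

\bibitem{BC} S.~Brazitikos and A.~Carbery, Factorisation, Brascamp--Lieb and multilinear Kakeya via optimal mass transport, arXiv:2612.38910.

\bibitem{BLMR} D.~Burns, N.~Levenberg, S.~Ma'u and Sz.~R\'ev\'esz, Monge--Amp\`ere measures for convex bodies and Bernstein--Markov type inequalities, arXiv:0705.1095.

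\bibitem{CV} A.~Carbery and S.~I.~Valdimarsson, The endpoint multilinear Kakeya theorem via the Borsuk--Ulam theorem, J. Funct. Anal. 264 (2013), 1643--1663.

\bibitem{D} J.-P.~Demailly, A numerical criterion for very ample line bundles, J. Differential Geom. 37 (1993), 323--374.

\bibitem{Gr} P.~T.~Gressman, Testing conditions for multilinear Radon--Brascamp--Lieb inequalities, Trans. Amer. Math. Soc. 377 (2024).

\bibitem{G} L.~Guth, The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture, Acta Math. 205 (2010), 263--286.

\bibitem{HJ} Y.~He and C.~Jian, Endpoint curved Kakeya--Brascamp--Lieb inequalities and low regularity, arXiv:2612.20799.

\bibitem{L} M.~Lundin, The extremal PSH for the complement of convex, symmetric subsets of $\R^N$, Michigan Math. J. 32 (1985), 197--201.

\bibitem{Ma} D.~Maldague, Regularized Brascamp--Lieb inequalities and an application, Q. J. Math. 73 (2022), 311--331.

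\bibitem{RS} C.~A.~Rogers and G.~C.~Shephard, The difference body of a convex body, Arch. Math. 8 (1957), 220--233.

\bibitem{WZ} H.~Wang and J.~Zahl, Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions, arXiv:2502.17655.

\bibitem{Y} S.-T.~Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I, Comm. Pure Appl. Math. 31 (1978), 339--411.

\bibitem{Z} R.~Zhang, The endpoint perturbed Brascamp--Lieb inequalities with examples, Anal. PDE 11 (2018), 555--581.

\bibitem{ZK} P.~Zorin-Kranich, Kakeya--Brascamp--Lieb inequalities, Collect. Math. 71 (2020), 471--492.

\end{thebibliography}

\end{document}
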